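\documentclass[12pt,reqno]{amsart}
\usepackage[a4paper]{geometry}
\usepackage[utf8]{inputenc}
\usepackage{amssymb}

\numberwithin{equation}{section}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{corol}[theo]{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\RR}{\mathcal{R}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Hodge Laplacian and exponential tilts]{Dimension-free spectral gaps for differential forms and applications to convex bodies}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}\noindent
We determine the first eigenvalue of the Hodge Laplacian on $p$-forms of a convex body, up to a factor which is polynomial in $p$ and independent of the dimension. The result holds for every log-concave measure with finite exponential moments, and the answer is expressed through the covariances of its exponential tilts. This extends the Kannan--Lov\'asz--Simonovits theorem to every degree and removes the dimension from the two-sided estimates of Savo. Examples show that neither the covariance matrix nor the John ellipsoid can give such a formula.
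\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{Section1}

This paper is concerned with the following problem: find the order of magnitude of the first eigenvalue $\lambda_p$ of the Hodge Laplacian on the $p$-forms of a convex body of $\R^n$, with constants which do not depend on $n$. We use the absolute boundary conditions. Thus $\lambda_1$ is the Neumann spectral gap, $\lambda_n$ is the first Dirichlet eigenvalue, and $\lambda_2$ is the first Maxwell eigenvalue when $n=3$. We work more generally with a log-concave probability measure
\[
d\mu=e^{-V}dx,
\]
for which the Hodge Laplacian is unitarily equivalent to a Witten Laplacian.

For $p=1$, this is the problem of Kannan, Lov\'asz and Simonovits \cite{KLS}, who conjectured that $1/\lambda_1$ is comparable to the largest eigenvalue of the covariance matrix. Their conjecture has just been proved, see Song and Zhang \cite{SZ}, Bizeul, Klartag and Lehec \cite{BKL}, and Balasubramanian and Kasiviswanathan \cite{BK}. Much less is known for $p\geq2$. Guerini and Savo \cite{GS} showed that $\lambda_p$ is non-decreasing in $p$ and estimated it in terms of the diameter. Licht \cite{Lic} extended the monotonicity to non-smooth bodies, and Le Peutrec \cite{LeP} obtained Brascamp--Lieb inequalities for forms. The closest result to ours is due to Savo \cite{Sav}: $\lambda_p$ is comparable to $\ell_p^{-2}$, where $\ell_p$ is the $p$-th semi-axis of the John ellipsoid. The ratio between his two constants grows at least exponentially with $n$. To our knowledge, no dimension-free two-sided estimate was available in any degree $p\geq2$.

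A natural guess would be that $1/\lambda_p$ is comparable to the $p$-th eigenvalue of the covariance matrix. This is false for $p=2$. A form of low energy may live in a region of exponentially small measure, where the body is much wider than in its bulk. Such regions are detected by the tilted measures $\mu_\theta$, proportional to $e^{\langle\theta,x\rangle}\mu$. Let $\sigma_p(\theta)^2$ be the $p$-th largest eigenvalue of the covariance matrix of $\mu_\theta$. Our main result is that, as soon as $\mu$ has finite exponential moments,
\begin{equation}\label{E1.1}
c\,p^{-14}\,\RR_p(\mu)\leq\lambda_p(\mu)\leq C\,p^{5}\,\RR_p(\mu),\qquad
\RR_p(\mu)=\inf_{\theta\in\R^n}\left(|\theta|^2+\frac1{\sigma_p(\theta)^2}\right),
\end{equation}
where $c$ and $C$ are universal. This solves the problem in each fixed degree. The powers of $p$ are surely not optimal, and we leave the right ones open. The case $p=1$ is an input of the proof, which we do not reprove. With the earlier logarithmic bound of Klartag \cite{Kla} in its place, our argument gives \eqref{E1.1} up to a power of $\log n$.

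Both inequalities come from changing the weight of the Laplacian on forms. Twisting by a scalar weight goes back to Witten \cite{Wit}, and to the decay estimates of Agmon \cite{Agm}; twists of the Laplacian on $1$-forms are used to bound spectral gaps in \cite{ABJ} and \cite{Hug}. We also borrow the Gaussian windows of Eldan's localisation \cite{Eld}, here of low rank, and an isoperimetric theorem of E.~Milman \cite{Mil}. The main point of the lower bound is to find the right tilt with windows in fewer than $p^2$ directions, wherever the form is located. For the upper bound we use a \v Cech--de Rham descent, a tool which gives lower bounds in \cite{McG} and \cite{CN}.

The paper is organised as follows. Section \ref{Section2} defines $\lambda_p$, recalls the Bochner formula and reduces lower bounds to smooth potentials. In Section \ref{Section3}, we bound the mean of a form by its energy. Section \ref{Section4} describes the effect of a change of weight on eigenvalues, covariances and barycentres. In Section \ref{Section5}, we show that a function of small energy cannot be supported too far in the tail of a measure. The two halves of \eqref{E1.1} are Theorems \ref{T6.1} and \ref{T7.1}, proved in Sections \ref{Section6} and \ref{Section7}. They imply that $\lambda_p$ can be read on marginals of dimension $p+1$ (Corollary \ref{C7.3}). In Section \ref{Section8}, we obtain Savo's theorem with polynomial constants and show on examples that tilts are necessary.

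\section{Hodge Laplacian and Bochner formula}\label{Section2}

The letters $c$ and $C$ denote positive universal constants, which may change from line to line. Let $\Omega\subset\R^n$ be open and convex, and let $\nu$ be a finite measure on $\Omega$ whose density has a locally bounded logarithm. On forms with coefficients in $L^2(\nu)$, the exterior derivative $d$ is taken in the sense of distributions on $\Omega$, with its maximal domain. We denote by $d^*$ its Hilbert adjoint. For $1\leq p\leq n$, we set
\begin{equation}\label{E2.1}
Q_\nu(\omega)=\|d\omega\|_\nu^2+\|d^*\omega\|_\nu^2,\qquad
\lambda_p(\nu)=\inf_{\omega\neq0}\frac{Q_\nu(\omega)}{\|\omega\|_\nu^2},
\end{equation}
where $\omega$ runs over the $p$-forms in the domains of $d$ and $d^*$. For the uniform measure on a smooth convex body $K$, this is the first eigenvalue $\lambda_p(K)$ of the Hodge Laplacian with absolute boundary conditions.

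We denote by $\LL$ the class of log-concave probability measures $\mu=e^{-V}dx$ such that
\[
\Lambda(\theta)=\log\int e^{\langle\theta,x\rangle}\,d\mu<+\infty,\qquad\forall\theta\in\R^n.
\]
For such a measure, $\Omega$ is the interior of $\{V<+\infty\}$. The tilt $\mu_\theta=e^{\langle\theta,x\rangle-\Lambda(\theta)}\mu$ has barycentre $a(\theta)=\nabla\Lambda(\theta)$ and covariance $A_\mu(\theta)=\nabla^2\Lambda(\theta)$. The eigenvalues of $A_\mu(\theta)$ are $\sigma_1(\theta)^2\geq\dots\geq\sigma_n(\theta)^2$, and we write $\sigma_k(\mu)$ for $\sigma_k(0)$. A dilation of ratio $t$ divides both $\lambda_p(\mu)$ and $\RR_p(\mu)$ by $t^2$.

The number $\lambda_p$ controls the size of primitives. This is the classical duality of \cite{Hor}.

\begin{lemma}\label{L2.1}
Let $b>0$. If $\lambda_p(\nu)\geq b$, then every closed $p$-form $\omega\in L^2(\nu)$ can be written $\omega=d\beta$ with $b\|\beta\|_\nu^2\leq\|\omega\|_\nu^2$. Conversely, if this property holds in degrees $p$ and $p+1$, then $\lambda_p(\nu)\geq b$.
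\end{lemma}

\begin{proof}
Write a $p$-form as $\alpha=\alpha_1+\alpha_2$, with $\alpha_1$ closed and $\alpha_2$ orthogonal to the closed forms, so that $d^*\alpha_2=0$. If $\lambda_p\geq b$ and $\alpha$ is in the domain of $d^*$, then
\[
|\langle\omega,\alpha\rangle_\nu|=|\langle\omega,\alpha_1\rangle_\nu|\leq b^{-1/2}\|\omega\|_\nu\|d^*\alpha\|_\nu,
\]
and the Riesz representation theorem gives $\beta$. Conversely, write $\alpha_1=d\beta$ with $b\|\beta\|_\nu^2\leq\|\alpha_1\|^2_\nu$. From $\|\alpha_1\|_\nu^2=\langle\beta,d^*\alpha\rangle_\nu$ we get $b\|\alpha_1\|_\nu^2\leq\|d^*\alpha\|_\nu^2$. As $\alpha_2$ is the primitive of $d\alpha$ of least norm, $b\|\alpha_2\|_\nu^2\leq\|d\alpha\|_\nu^2$.
\end{proof}

We say that $\mu\in\LL$ is smooth if $V$ is finite and $C^\infty$ on $\R^n$. In this case, smooth compactly supported forms are a core for $Q_\mu$, and they satisfy the Bochner formula (see \cite{Hel}):
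\begin{equation}\label{E2.2}
Q_\mu(\omega)=\int e_V(\omega)\,d\mu,\qquad
e_V(\omega)=|\nabla\omega|^2+\sum_{|I|=p-1}\langle\nabla^2V\,\omega_I,\omega_I\rangle .
\end{equation}
Here $I$ runs over increasing multi-indices, and $\omega_I$ is the $1$-form with coefficients $(\omega_{jI})_j$. Since $\sum_I|\omega_I|^2=p|\omega|^2$ and $\nabla^2V\geq0$, we have
\begin{equation}\label{E2.3}
\sum_{|I|=p-1}Q_\mu(\omega_I)\leq p\,Q_\mu(\omega).
\end{equation}
The next lemma allows us to prove lower bounds for smooth measures only.

\begin{lemma}\label{L2.2}
Let $\mu\in\LL$ and $b,r,\delta>0$. Assume that every smooth $\nu\in\LL$ such that $\sup_{|\theta|\leq r}\|A_\nu(\theta)-A_\mu(\theta)\|<\delta$ satisfies $\lambda_q(\nu)\geq b$, for $q\in\{p,p+1\}$ with $q\leq n$. Then $\lambda_p(\mu)\geq b$.
\end{lemma}

\begin{proof}
Let $K\subset\Omega$ be a compact convex body. Extend $V|_K$ to a Lipschitz convex function $\tilde V$ on $\R^n$, and let $V_k$ be the mollification at scale $1/k$ of $\tilde V+k\dist(\cdot,K)^2$. Then $V_k$ tends to $V$ uniformly on $K$, and to $+\infty$ outside $K$. The functions $e^{-V_k}$ are dominated by a fixed Gaussian function. By dominated convergence, if $K$ and then $k$ are large enough, the probability measure proportional to $e^{-V_k}dx$ satisfies the assumption.

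Let $\omega\in L^2(\mu)$ be a closed $q$-form. Near $K$, a mollification of $\omega$ is smooth and closed. It is therefore equal to $d\alpha$ there, with $\alpha$ smooth and compactly supported. Lemma \ref{L2.1} gives $\beta_k$ such that $d\beta_k=d\alpha$ and
\[
b\int|\beta_k|^2e^{-V_k}dx\leq\int|d\alpha|^2e^{-V_k}dx\xrightarrow[k\to\infty]{}\int_K|d\alpha|^2\,d\mu .
\]
We take weak limits three times: as $k\to\infty$, as the mollification of $\omega$ is removed, and as $K$ increases to $\Omega$. This gives a primitive $\beta$ of $\omega$ on $\Omega$ with $b\|\beta\|_\mu^2\leq\|\omega\|_\mu^2$. We conclude by Lemma \ref{L2.1}.
\end{proof}

\section{A Cram\'er--Rao inequality for forms}\label{Section3}

In this section we compare the norm of a form with its energy, treating its variance and its mean separately. For the variance we use the following theorem, in its affine invariant form.

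\begin{theo}[KLS theorem \cite{SZ,BKL,BK}]\label{T3.1}
For every log-concave probability measure $\nu$ on $\R^n$ and every locally Lipschitz $f\in L^2(\nu)$,
\[
\Var_\nu(f)\leq C\int\langle\Cov(\nu)\nabla f,\nabla f\rangle\,d\nu .
\]
\end{theo}

The mean is controlled by the $p$ longest directions.

\begin{prop}\label{P3.2}
Let $\mu\in\LL$ be smooth, let $\omega$ be a smooth compactly supported $p$-form, and let $\bar\omega=\int\omega\,d\mu$. Then
\begin{equation}\label{E3.1}
|\bar\omega|^2\sum_{k=1}^p\sigma_k(\mu)^{-2}\leq p\,Q_\mu(\omega).
\end{equation}
\end{prop}

\begin{proof}
Let $A=A_\mu(0)$. For every vector $v$, an integration by parts gives
\[
\langle\bar\omega_I,v\rangle=\int\langle v,x-a(0)\rangle\,d^*\omega_I\,d\mu\leq\langle Av,v\rangle^{1/2}Q_\mu(\omega_I)^{1/2}.
\]
Hence $\langle A^{-1}\bar\omega_I,\bar\omega_I\rangle\leq Q_\mu(\omega_I)$. By \eqref{E2.3}, the matrix $\Gamma=\sum_I\bar\omega_I\otimes\bar\omega_I$ satisfies $\tr(A^{-1}\Gamma)\leq pQ_\mu(\omega)$. Moreover, $\langle\Gamma v,v\rangle=|\iota_v\bar\omega|^2\leq|\bar\omega|^2|v|^2$ and $\tr\Gamma=p|\bar\omega|^2$. So $\tr(A^{-1}\Gamma)$ is at least $|\bar\omega|^2$ times the sum of the $p$ smallest eigenvalues of $A^{-1}$.
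\end{proof}

\begin{corol}\label{C3.3}
For all $\mu\in\LL$ and $1\leq p\leq n$, we have $\lambda_p(\mu)\geq c/\sigma_1(\mu)^2$.
\end{corol}

\begin{proof}
By Lemma \ref{L2.2}, we can assume that $\mu$ is smooth. Inequality \eqref{E3.1} gives $|\bar\omega|^2\leq\sigma_1(\mu)^2Q_\mu(\omega)$. Theorem \ref{T3.1}, applied to each coefficient, and \eqref{E2.2} give $\|\omega-\bar\omega\|_\mu^2\leq C\sigma_1(\mu)^2Q_\mu(\omega)$.
\end{proof}

\section{Twisted measures and exponential tilts}\label{Section4}

We now study how our quantities vary with the weight. We begin with the eigenvalue.

\begin{prop}\label{P4.1}
Let $\mu\in\LL$ and let $h$ be an $L$-Lipschitz function. Then
\[
\left|\sqrt{\lambda_p(e^h\mu)}-\sqrt{\lambda_p(\mu)}\right|\leq\frac L2 .
\]
\end{prop}

\begin{proof}
The multiplication by $e^{h/2}$ is unitary from $L^2(e^h\mu)$ onto $L^2(\mu)$. It transforms $d$ into $d-\frac12dh\wedge$, with the domain of $d$. As the perturbation is bounded, it transforms the adjoint into $d^*-\frac12\iota_{\nabla h}$, with the domain of $d^*$. The result follows from the triangle inequality and the identity $|dh\wedge\omega|^2+|\iota_{\nabla h}\omega|^2=|\nabla h|^2|\omega|^2$.
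\end{proof}

We need two standard facts, which can be found in \cite{BGVV} and \cite{BM}. The first one is Borell's lemma: if $\nu$ is a log-concave probability measure and $\ell\not\equiv0$ is affine, then
\begin{equation}\label{E4.1}
\nu\left(|\ell|\geq t\int|\ell|\,d\nu\right)\leq2e^{-ct},\qquad\forall t\geq0 .
\end{equation}
It has the following consequences. The $L^1$ and $L^2$ norms of $\ell$ are comparable. If $\ell$ is centred, with small enough variance, then $\int e^\ell d\nu\leq e$. Finally, conditioning $\nu$ on a set of measure $e^{-u}$ multiplies $\int\ell^2d\nu$ by at most $C(1+u)^2$. The second fact concerns a probability measure $\nu$ on $\R^k$ proportional to $e^{-U}dx$, with $U$ convex. If $z$ is its barycentre, then
\begin{equation}\label{E4.2}
U(z)\leq\int U\,d\nu\leq\inf U+k .
\end{equation}

The next lemma says that a window of low rank, placed near the barycentre, cannot increase the covariance by much.

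\begin{lemma}\label{L4.2}
Let $\nu\in\LL$ have barycentre $z$, and let $P$ be the orthogonal projection on a subspace $E$ of dimension $m$. Let $g:E\to[0,+\infty]$ be convex and finite near $Pz$, with $g(Pz)\leq M$. Let $\nu'$ be the probability measure proportional to $e^{-g\circ P}\nu$. Then $\int g\circ P\,d\nu'\leq2(m+1)+M$ and, for all $f\in\R^n$,
\[
\int\langle f,x-z\rangle^2\,d\nu'\leq C(m+1+M)^2\,\langle\Cov(\nu)f,f\rangle .
\]
\end{lemma}

\begin{proof}
We can assume that $z=0$ and replace $\nu$ by its marginal on $E+\R f$, of dimension $k\leq m+1$. Let $e^{-U}$ be its density and $U_0=\inf U$. Applying \eqref{E4.2} to $\nu'$ and then to $\nu$, we obtain
\begin{equation}\label{E4.3}
\int(U-U_0+g\circ P)\,d\nu'\leq U(0)-U_0+M+k\leq2k+M .
\end{equation}
This gives the first claim. Let $\varphi=\pm cf/\langle\Cov(\nu)f,f\rangle^{1/2}$, so that $\int e^{\langle\varphi,v\rangle}d\nu(v)\leq e$. Fix $x$ and substitute $v=(x+w)/2$. Using the convexity of $U$, and then $e^{-U/2}\geq e^{U_0/2}e^{-U}$, we get
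\[
e\geq2^{-k}\,e^{(\langle\varphi,x\rangle-U(x)+U_0)/2}\int e^{\langle\varphi,w\rangle/2}\,d\nu(w).
\]
The last integral is at least $1$ by Jensen's inequality. Thus $|\langle\varphi,x\rangle|\leq U(x)-U_0+Ck$. By \eqref{E4.3}, $\int|\langle\varphi,x\rangle|d\nu'\leq C(k+M)$, and \eqref{E4.1} ends the proof.
\end{proof}

Finally, the barycentre of a small tilt moves essentially along the long directions.

\begin{lemma}\label{L4.3}
Let $\mu\in\LL$. For all $\theta,\theta',f\in\R^n$,
\[
|\langle f,a(\theta')-a(\theta)\rangle|\leq C\langle A_\mu(\theta)f,f\rangle^{1/2}\big(1+\langle\theta'-\theta,a(\theta')-a(\theta)\rangle\big).
\]
\end{lemma}

\begin{proof}
Let $\varphi=\pm cf/\langle A_\mu(\theta)f,f\rangle^{1/2}$. By \eqref{E4.1}, $\Lambda(\theta+\varphi)\leq\Lambda(\theta)+\langle\varphi,a(\theta)\rangle+1$. On the other hand, the convexity of $\Lambda$, used at $\theta'$ and then at $\theta$, gives
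\[
\Lambda(\theta+\varphi)\geq\Lambda(\theta)+\langle\theta'-\theta,a(\theta)\rangle+\langle\theta+\varphi-\theta',a(\theta')\rangle .
\]
It remains to compare these two inequalities.
\end{proof}

\section{Isoperimetry in a cylinder}\label{Section5}

The forms that we will meet may be supported in sets of very small measure, about which the Poincar\'e inequality says too little. We use instead Theorem 1.1 of \cite{Mil}, in the following form. Let $\nu$ be a log-concave probability measure on $\R^n$, $n\geq2$, and let $\alpha$ be a non-decreasing function. Assume that, for every $r$, the $r$-neighbourhood of any set of measure at least $1/2$ has measure at least $1-e^{-\alpha(r)}$. Then the boundary measure of a Borel set $B$ with $\nu(B)=e^{-u}\leq1/2$ satisfies
\begin{equation}\label{E5.1}
\nu^+(B)\geq c\min\left(\frac{ue^{-u}}{\alpha^{-1}(u)},\frac1{\alpha^{-1}(\log4)}\right).
\end{equation}
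(The constants of \cite{Mil} can be chosen to depend only on $\alpha^{-1}(\log4)$, which gives \eqref{E5.1} by scaling.)

\begin{prop}\label{P5.1}
Let $\nu$ be a log-concave probability measure on $\R^n$, $n\geq2$, and let $P$ be the orthogonal projection on a subspace $E$. Let $D,\varepsilon\geq1$ and $s>0$, with $\varepsilon s$ smaller than a universal constant. Assume that $Px$ stays in a ball of radius $D$ on the support of $\nu$, and that $\Cov(\nu)\leq s^2$ on $E^\perp$. Let $F$ be a compactly supported Lipschitz function such that
\[
\int|\nabla F|^2d\nu\leq\varepsilon^2\int F^2d\nu,\qquad\int F^2d\nu>0 .
\]
If $\ell$ is affine, $\int|\ell|\,d\nu\leq1$ and $\ell\geq t$ on $\{F\neq0\}$, then $t\leq C\varepsilon D$.
\end{prop}

\begin{proof}
We have $\Cov(\nu)\leq2D^2P+2s^2(1-P)$. By Theorem \ref{T3.1}, $\nu$ satisfies a Poincar\'e inequality with a universal constant for the Euclidean structure
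\[
N(v)^2=D^{-2}|Pv|^2+s^{-2}|v-Pv|^2 .
\]
By the theorem of Gromov and V.~Milman \cite{GM}, the points at $N$-distance at least $\rho$ from a set of measure at least $1/2$ have measure at most $e^{-c\rho}$. Two points of the support at $N$-distance less than $\rho$ are at Euclidean distance less than $2D+s\rho$. So \eqref{E5.1} applies with $\alpha^{-1}(u)=2D+Csu$. For $\nu(B)=e^{-u}\leq1/4$, it reads
\[
\nu^+(B)\geq\frac{cu}{D+su}\,\nu(B).
\]
We can assume that $t$ exceeds a large universal constant. By \eqref{E4.1}, every $B\subset\{\ell\geq t\}$ then has $u\geq\max(ct,\log4)$. The co-area inequality applied to $F^2$ gives
\[
\frac{ct}{D+st}\int F^2d\nu\leq\int|\nabla F^2|\,d\nu\leq2\varepsilon\int F^2d\nu .
\]
Hence $ct\leq2\varepsilon D+2\varepsilon st$, and the last term is absorbed when $\varepsilon s$ is small.
\end{proof}

\section{Spectral gap: the lower bound}\label{Section6}

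This section is devoted to the first inequality in \eqref{E1.1}.

\begin{theo}[Lower bound]\label{T6.1}
For all $\mu\in\LL$ and $1\leq p\leq n$, we have
\[
\lambda_p(\mu)\geq c\,p^{-14}\,\RR_p(\mu).
\]
\end{theo}

It is a consequence of the following criterion.

\begin{prop}\label{P6.2}
There are universal constants $C_0,c_0>0$ with the following property. Let $\kappa=C_0p^{7/2}$ and $\tau=c_0p^{-7}$. If $\mu\in\LL$ is smooth and
\begin{equation}\label{E6.1}
\sigma_p(\theta)\leq\tau\qquad\text{for all }|\theta|\leq\kappa,
\end{equation}
then $\lambda_p(\mu)\geq1$.
\end{prop}

Let us explain the idea. Given a form of small energy, we confine it in the long directions of $\mu$, and we tilt $\mu$ towards it. The tilt may have new long directions, along which the form is still far away, so we repeat the operation. Each time the tilt misses the form, it does so in a direction almost orthogonal to the previous ones. After $p$ failures, these directions would all be long for one and the same tilt, which \eqref{E6.1} forbids.

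\begin{proof}
For $p=1$, this is Corollary \ref{C3.3}. Let $p\geq2$ and $\eta=1/(25\sqrt p)$. The constant $C_0$ is chosen in Step 2, and $c_0$ is chosen last. Assume, for a contradiction, that $Q_\mu(\omega_0)\leq\|\omega_0\|_\mu^2$ for a non-zero smooth compactly supported $p$-form $\omega_0$.

\smallskip
\emph{Step 1: windows and tilts.} We construct increasing subspaces $E_j$, with orthogonal projections $P_j$, cubes $S_j\subset E_j$, and non-zero forms $\omega_j$ supported in $P_j^{-1}(S_j)$. We start from $E_0=S_0=\{0\}$.

Let $0\leq j\leq p$, and assume that $E_j$, $S_j$ and $\omega_j$ are constructed. Let $\theta_j$ maximise the function
\[
\theta\longmapsto\min_{x\in S_j}\langle\theta,x\rangle-\Lambda(\theta)
\]
on the ball $\{\theta\in E_j:|\theta|\leq\kappa\}$, and set $z_j=a(\theta_j)$. The first term is concave and $\Lambda$ is differentiable. Hence $\theta_j$ also maximises $\min_{x\in S_j}\langle\theta,x-z_j\rangle$ on this ball. In other words,
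\begin{equation}\label{E6.2}
\min_{x\in S_j}\langle\theta_j,x-z_j\rangle=\kappa\dist(P_jz_j,S_j)\geq0 .
\end{equation}
Let $E_{j+1}$ be spanned by $E_j$ and the first $p-1$ eigenvectors of $A_\mu(\theta_j)$. Let $G_j$ be the orthogonal complement of $E_j$ in $E_{j+1}$. Then $\dim G_j\leq p-1$ and, by \eqref{E6.1},
\begin{equation}\label{E6.3}
A_\mu(\theta_j)\leq\tau^2\quad\text{on }E_{j+1}^\perp .
\end{equation}

Fix $\chi\in C_c^\infty(-1,1)$ with $\sum_{k\in\mathbb Z}\chi(t-k)^2=1$. Taking products in orthonormal coordinates of $G_j$, we get functions $\chi_k$ of the projection of $x$ on $G_j$. They are supported in cubes of side $2$, and satisfy $\sum\chi_k^2=1$ and $\sum|\nabla\chi_k|^2\leq Cp$. By \eqref{E2.2},
\[
\sum_kQ_\mu(\chi_k\omega_j)\leq Q_\mu(\omega_j)+Cp\,\|\omega_j\|_\mu^2,\qquad\sum_k\|\chi_k\omega_j\|_\mu^2=\|\omega_j\|_\mu^2 .
\]
We choose a non-zero $\omega_{j+1}=\chi_k\omega_j$ whose Rayleigh quotient exceeds that of $\omega_j$ by at most $Cp$. We let $S_{j+1}$ be the sum of $S_j$ and of the corresponding closed cube of $G_j$.

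We write $E$, $P$, $S$ and $\omega$ for the objects of index $p+1$. Then $m=\dim E\leq p^2-1$, the form $\omega$ is supported in $P^{-1}(S)$, and
\begin{equation}\label{E6.4}
Q_\mu(\omega)\leq\varepsilon^2\|\omega\|_\mu^2,\qquad\varepsilon=Cp\geq p .
\end{equation}
The cube $S$ lies within distance $p$ of its centre $y$, and $P_jS=S_j$. For $0\leq j\leq p$, we set
\[
u_j=y-Pz_j,\qquad D_j=|u_j| .
\]

\smallskip
\emph{Step 2: the vector $u_j$ is almost in $G_j$.} We claim that, for $0\leq j\leq p$,
\begin{equation}\label{E6.5}
|P_ju_j|\leq2p+\eta D_j,\qquad|(P-P_{j+1})u_j|\leq2p+\eta D_j .
\end{equation}
Let $\nu$ be the probability measure proportional to
\[
e^{-|\langle\theta_j,x-z_j\rangle|}\,\mathbf 1_{\{|P(x-z_j)|\leq D_j+p\}}\,\mu_{\theta_j}.
\]
By \eqref{E6.2}, the density of $\nu$ with respect to $\mu$ is a positive constant on $P^{-1}(S)$. By \eqref{E2.2} and \eqref{E6.4}, the function $F=|\omega|$ therefore satisfies $\int|\nabla F|^2d\nu\leq\varepsilon^2\int F^2d\nu$. As $\theta_j\in E$, Lemma \ref{L4.2} applies to $\mu_{\theta_j}$ with $M=0$. Together with \eqref{E6.3}, it gives, for every unit vector $f\perp E_{j+1}$,
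\[
\int|\langle\theta_j,x-z_j\rangle|\,d\nu\leq2p^2,\qquad\int\langle f,x-z_j\rangle^2d\nu\leq s^2,\qquad s=Cp^2\tau .
\]
For $c_0$ small, we can use Proposition \ref{P5.1} with $D=D_j+p$. We first take $\ell(x)=\langle\theta_j,x-z_j\rangle/(2p^2)$. In view of \eqref{E6.2}, we obtain
\[
|P_ju_j|\leq p+\dist(P_jz_j,S_j)\leq p+\frac{Cp^2\varepsilon}{\kappa}(D_j+p).
\]
We then take $\ell(x)=\langle f,x-z_j\rangle/s$, where $f$ is the direction of $(P-P_{j+1})u_j$. On $P^{-1}(S)$ we have $s\ell\geq|(P-P_{j+1})u_j|-p$. Hence
\[
|(P-P_{j+1})u_j|\leq p+Cs\varepsilon(D_j+p).
\]
We fix $C_0$ so that $Cp^2\varepsilon/\kappa\leq\eta$. For $c_0$ small we also have $Cs\varepsilon\leq\eta$, and \eqref{E6.5} follows.

\smallskip
\emph{Step 3: one of the tilts reaches the form.} We claim that
\begin{equation}\label{E6.6}
D_j\leq10p/\eta\qquad\text{for some }j<p .
\end{equation}
All the $\theta_j$ lie in $E$, so $\langle\theta_i-\theta_j,z_i-z_j\rangle\leq2\kappa(D_i+D_j)$. For $c_0$ small, Lemma \ref{L4.3} shows that every unit vector $f\in E$ with $\langle A_\mu(\theta_j)f,f\rangle\leq\tau^2$ satisfies
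\begin{equation}\label{E6.7}
|\langle f,u_i-u_j\rangle|\leq1+\eta(D_i+D_j),\qquad0\leq i\leq p .
\end{equation}
Assume that \eqref{E6.6} fails, and let $j<p$. Using \eqref{E6.3}, \eqref{E6.5} and \eqref{E6.7}, we get
\begin{align*}
D_p&\leq|P_pu_p|+|(P-P_{j+1})u_j|+|(P-P_{j+1})(u_p-u_j)|\\
&\leq4p+1+2\eta(D_p+D_j).
\end{align*}
Thus $D_p\leq10p+4\eta D_j\leq5\eta D_j$.

Let $H$ be the set of vectors of $E$ which are orthogonal to the first $p-1$ eigenvectors of $A_\mu(\theta_p)$. Its codimension in $E$ is at most $p-1$, and $A_\mu(\theta_p)\leq\tau^2$ on $H$. Set $w_j=u_j/D_j$. By \eqref{E6.7}, used with the tilt $\theta_p$, every unit vector $f\in H$ satisfies
\begin{equation}\label{E6.8}
|\langle f,w_j\rangle|\leq\frac{D_p+1+\eta(D_p+D_j)}{D_j}\leq8\eta,\qquad0\leq j<p .
\end{equation}
On the other hand, by \eqref{E6.5}, the unit vector $w_j$ is within distance $3\eta$ of $G_j$. Let $g_j$ be its normalised projection on $G_j$. The vectors $g_0,\dots,g_{p-1}$ are orthonormal, so their span contains a unit vector $f\in H$. Choose $j$ such that $|\langle f,g_j\rangle|\geq p^{-1/2}=25\eta$. Then
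\[
|\langle f,w_j\rangle|\geq25\eta(1-3\eta)-3\eta>8\eta .
\]
This contradicts \eqref{E6.8} and proves \eqref{E6.6}.

\smallskip
\emph{Step 4: a finer window.} Fix $j$ as in \eqref{E6.6}. Let $T=C_1\varepsilon^2$, where $C_1\geq1$ is a large universal constant. For $v\in E$, let $\mu^v$ be the probability measure proportional to $e^{-T|Px-v|^2/2}\mu$. By \eqref{E6.4} and a Gaussian integration in $v$,
\[
\int_E\int\Big(e_V(\omega)+\big(|Px-v|^2-\varepsilon^2-\tfrac mT\big)|\omega|^2\Big)e^{-T|Px-v|^2/2}\,d\mu(x)\,dv\leq0 .
\]
As $m/T\leq\varepsilon^2$, there exists $v$ such that
\begin{equation}\label{E6.9}
\int\big(e_V(\omega)+|Px-v|^2|\omega|^2\big)\,d\mu^v\leq2\varepsilon^2\|\omega\|_{\mu^v}^2 .
\end{equation}
In particular, $\dist(v,S)\leq2\varepsilon$.

The measure $\mu^v$ is proportional to $e^{-g\circ P}\mu_{\theta_j}$, where $g(u)=\frac T2|u-v+\theta_j/T|^2$. We have
\[
g(Pz_j)\leq\frac T2\left(D_j+p+2\varepsilon+\frac\kappa T\right)^2\leq Cp^5 .
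\]
Lemma \ref{L4.2} gives $\Cov(\mu^v)\leq Cp^{10}A_\mu(\theta_j)$. By \eqref{E6.1} and \eqref{E6.3},
\begin{equation}\label{E6.10}
\sigma_p(\mu^v)^2\leq Cp^{10}\tau^2,\qquad\Cov(\mu^v)\leq Cp^{10}\tau^2\quad\text{on }E^\perp .
\end{equation}
On $E$, we have $\Cov(\mu^v)\leq1/T$, by Pr\'ekopa's theorem and the Brascamp--Lieb inequality \cite{BL}. For $c_0$ small, it follows that $\sigma_1(\mu^v)^2\leq2/T$.

Let $\bar\omega=\int\omega\,d\mu^v$. By Theorem \ref{T3.1} and \eqref{E6.9}, we have $\|\omega-\bar\omega\|_{\mu^v}^2\leq C\varepsilon^2T^{-1}\|\omega\|_{\mu^v}^2$. We fix $C_1$ so that this factor is at most $1/2$. Then $|\bar\omega|^2\geq\frac12\|\omega\|_{\mu^v}^2$. The potential of $\mu^v$ has Hessian $\nabla^2V+TP$, so \eqref{E2.2} and \eqref{E6.9} give
\[
Q_{\mu^v}(\omega)\leq(2\varepsilon^2+pT)\|\omega\|_{\mu^v}^2\leq Cp^3\|\omega\|_{\mu^v}^2 .
\]
Proposition \ref{P3.2}, applied to $\mu^v$, and \eqref{E6.10} now yield
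\[
\frac12\leq Cp^4\sigma_p(\mu^v)^2\leq Cp^{14}\tau^2=Cc_0^2 .
\]
The last constant does not depend on $c_0$. For $c_0$ small, this is the desired contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T6.1}]
The number $\RR_p(\mu)$ is positive and finite. After a dilation, we can assume that it equals $C_2p^{14}$, where $C_2$ is a large universal constant. For $|\theta|\leq C_0(p+1)^{7/2}$, we then have
\[
\sigma_p(\theta)\leq\frac{c_0}2(p+1)^{-7}.
\]
Since $\sigma_{p+1}\leq\sigma_p$, every smooth measure whose tilted covariances are close enough to those of $\mu$ on this ball satisfies \eqref{E6.1} in degrees $p$ and $p+1$. Proposition \ref{P6.2} and Lemma \ref{L2.2} give $\lambda_p(\mu)\geq1$.
\end{proof}

\section{Spectral gap: the upper bound}\label{Section7}

For $p=1$, an upper bound is obtained by testing a linear function. In higher degree we have no explicit test form, because constant forms may have infinite energy and may have small primitives. We show instead that the primitives of a suitable form cannot decay too fast.

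\begin{theo}[Upper bound]\label{T7.1}
For all $\mu\in\LL$, $1\leq p\leq n$ and $\theta\in\R^n$,
\[
\sqrt{\lambda_p(\mu)}\leq\frac{|\theta|}2+\frac{Cp^2\log(2p)}{\sigma_p(\theta)} .
\]
In particular, $\lambda_p(\mu)\leq Cp^5\,\RR_p(\mu)$.
\end{theo}

\begin{proof}
Let $\nu=\mu_\theta$. We can assume that $\nu$ is centred and that $\sigma_p(\nu)=1$. By Proposition \ref{P4.1}, it is enough to prove the following: if $L\geq0$ and
\begin{equation}\label{E7.1}
\sqrt{\lambda_p(\nu)}\geq1+L/2,
\end{equation}
then $L\leq Cp^2\log(2p)$.

Let $P$ be the projection on the span $E$ of the first $p$ eigenvectors of $\Cov(\nu)$, and let $\rho$ be the density of the marginal on $E$. We have $\Cov(\nu)\geq1$ on $E$ and $\Cov(\nu)\leq1$ on $E^\perp$. A centred log-concave density on $\R^p$ with covariance at least $1$ satisfies
\begin{equation}\label{E7.2}
C^{-p}\rho(0)\leq\rho\leq C^p\rho(0)
\end{equation}
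on the open ball $B$ of centre $0$ and radius $1/9$, see \cite[Theorem 5.14]{LV}.

\smallskip
\emph{Step 1: a cover by convex sets.} Let $v_0,\dots,v_p$ be the vertices of a regular simplex of $E$, with centre $0$ and circumradius $1/18$. Its barycentric coordinates $t_0,\dots,t_p$ are $18$-Lipschitz and equal $1/(p+1)$ at the origin. Set $r=1/(100(p+1))$. For $I\subset\{0,\dots,p\}$ with $1\leq|I|\leq p$, define
\[
U_I=\left\{u\in B:\ t_i(u)<\frac1{2(p+1)}\ \text{ for all }i\in I\right\},\qquad\Omega_I=\Omega\cap P^{-1}(U_I).
\]
The convex set $U_I$ is at distance at least $r$ from the ball $B(0,r)$, and it contains $B(v_k,r)$ for $k\notin I$. By \eqref{E7.2},
\begin{equation}\label{E7.3}
\nu(\Omega_I)\geq(2p)^{-Cp}\rho(0),\qquad\nu(P^{-1}B)\leq C^p\rho(0).
\end{equation}
Let $f\perp E$ be a unit vector. By Lemma \ref{L4.2}, the second moment of $\langle f,x\rangle$ under $\nu$ conditioned on $P^{-1}B$ is at most $Cp^2$. By \eqref{E7.3} and \eqref{E4.1}, it is at most $Cp^6$ after a further conditioning on $\Omega_I$. So the covariance of $\nu$ conditioned on $\Omega_I$ is at most $Cp^6$ in every direction. By Corollary \ref{C3.3} and Lemma \ref{L2.1}, every closed form $\gamma\in L^2(\Omega_I,\nu)$ of positive degree has a primitive $\zeta$ on $\Omega_I$ with
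\begin{equation}\label{E7.4}
\|\zeta\|_{L^2(\Omega_I,\nu)}\leq Cp^3\|\gamma\|_{L^2(\Omega_I,\nu)} .
\end{equation}

\smallskip
\emph{Step 2: a primitive which is small on the cover.} Let $\phi$ be a smooth function on $E$, supported in $B(0,r)$, with $\int\phi=1$ and $0\leq\phi\leq(2p)^{Cp}$. Let $\omega$ be the pull-back by $P$ of $\phi$ times the volume form of $E$. It is closed, and $\|\omega\|_\nu^2\leq(2p)^{Cp}\rho(0)$. Let $h(x)=L\dist(Px,B(0,r))$. By \eqref{E7.1} and Proposition \ref{P4.1}, we have $\lambda_p(e^h\nu)\geq1$. As $h$ vanishes on the support of $\omega$, Lemma \ref{L2.1} gives $\beta$ such that
\[
d\beta=\omega,\qquad\int|\beta|^2e^h\,d\nu\leq\|\omega\|_\nu^2 .
\]
On each $\Omega_{\{i\}}$, the form $\beta$ is closed and $h\geq Lr$. Therefore
\begin{equation}\label{E7.5}
\|\beta\|_{L^2(\Omega_{\{i\}},\nu)}^2\leq e^{-Lr}(2p)^{Cp}\rho(0).
\end{equation}

\smallskip
\emph{Step 3: descent.} We define closed forms $\gamma_I$ of degree $p-|I|$ on $\Omega_I$, by induction on $|I|$. Let $\gamma_{\{i\}}=\beta$. If $|I|<p$, let $\zeta_I$ be a primitive of $\gamma_I$ satisfying \eqref{E7.4}. For $J=\{j_0<\dots<j_k\}$ with $2\leq|J|\leq p$, set
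\[
\gamma_J=\sum_{l=0}^k(-1)^l\zeta_{J\setminus\{j_l\}}\quad\text{on }\Omega_J .
\]
This form is closed, since the \v Cech differential has square zero. When $|I|=p$, the form $\gamma_I$ is a constant. By \eqref{E7.3}, \eqref{E7.4} and \eqref{E7.5}, it satisfies
\begin{equation}\label{E7.6}
|\gamma_I|^2\leq(2p)^{Cp}e^{-Lr}.
\end{equation}

Choose $\tilde v_k\in\Omega$ with $P\tilde v_k=v_k$, and let $\Delta=[\tilde v_0,\dots,\tilde v_p]\subset\Omega$. Then $\int_\Delta\omega=\pm1$. The oriented face
\[
\Delta_I=(-1)^{\sum_{i\in I}i}\,[\tilde v_k:k\notin I]
\]
is a compact subset of $\Omega_I$. With these orientations, $\Delta_J$ appears in the boundary of $\Delta_{J\setminus\{j_l\}}$ with the sign $(-1)^l$. Let us convolve all the forms with the same mollifier, of small support. This preserves the above relations near the faces, the constants $\gamma_I$ for $|I|=p$, and the value of $\int_\Delta\omega$. Stokes' formula then gives
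\[
\int_\Delta\omega=\sum_{|I|=1}\int_{\Delta_I}\gamma_I=\sum_{|I|=2}\int_{\Delta_I}\gamma_I=\dots=\sum_{|I|=p}\pm\gamma_I .
\]
With \eqref{E7.6}, we obtain $1\leq(2p)^{Cp}e^{-Lr}$. Hence $L\leq Cp^2\log(2p)$.
\end{proof}

We have now proved \eqref{E1.1}.

\begin{theo}[KLS theorem in degree $p$]\label{T7.2}
For all $\mu\in\LL$ and $1\leq p\leq n$,
\[
c\,p^{-14}\,\RR_p(\mu)\leq\lambda_p(\mu)\leq C\,p^5\,\RR_p(\mu).
\]
\end{theo}

For $p=1$, Corollary \ref{C3.3} shows that $\RR_1(\mu)$ is comparable to $\sigma_1(\mu)^{-2}$, so no tilt is needed. The KLS theorem can also be stated by saying that the spectral gap is nearly attained on a marginal of dimension one. Here is the analogue for forms. We denote by $P_E\mu$ the marginal of $\mu$ on a subspace $E$.

\begin{corol}\label{C7.3}
For all $\mu\in\LL$ and $1\leq p<n$,
\[
c\,p^{-19}\lambda_p(\mu)\leq\inf_{\dim E=p+1}\lambda_p(P_E\mu)\leq C\,p^{19}\lambda_p(\mu).
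\]
\end{corol}

\begin{proof}
For $\theta\in E$, the tilt of $P_E\mu$ is the marginal of $\mu_\theta$. Its covariance is the compression of $A_\mu(\theta)$ to $E$. By Cauchy interlacing, $\RR_p(P_E\mu)\geq\RR_p(\mu)$. Equality holds if $E$ contains a minimiser $\theta$ for $\RR_p(\mu)$ and the first $p$ eigenvectors of $A_\mu(\theta)$. We conclude by Theorem \ref{T7.2}.
\end{proof}

\section{Examples in convex bodies}\label{Section8}

We end with a comparison between $\RR_p$ and the usual geometric quantities. Firstly, Theorem \ref{T7.2} gives the result of \cite{Sav} with polynomial constants.

\begin{corol}\label{C8.1}
Let $K\subset\R^n$ be a convex body whose John ellipsoid has semi-axes $\ell_1\geq\dots\geq\ell_n$. Then
\[
\frac{c}{p^{14}n^2\,\ell_p^2}\leq\lambda_p(K)\leq\frac{Cp^5n^2}{\ell_p^2} .
\]
\end{corol}

\begin{proof}
By John's theorem, $K$ is contained in the ellipsoid dilated by $n$ about its centre. By the min-max principle, $\sigma_p(\theta)\leq n\ell_p$ for all $\theta$. On the other hand, $K-a(0)$ is contained in the image of the ball of radius $n+1$ by $A_\mu(0)^{1/2}$, see \cite[Theorem 4.1]{KLS}. Hence $\ell_p\leq(n+1)\sigma_p(0)$.
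\end{proof}

The dimension cannot be removed from this statement. The unit ball and the cube $[-1,1]^n$ have the same John ellipsoid, while their spectral gaps are of order $n$ and $1$.

The next example shows that the covariance matrix is not sufficient either. For $n$ large, let
\[
K=\left\{(s,x,w)\in[0,n^2]\times\R\times\R^{n-2}:\ |x|\leq1+\frac sn,\ \ |w|_\infty\leq1-\frac s{n^2}\right\}.
\]
By symmetry, the coordinates are uncorrelated under every tilt in the direction of $s$. Under the uniform measure, $t=s/n^2$ has a density proportional to $(1+nt)(1-t)^{n-2}$. So $x$ and the coordinates of $w$ have bounded variances, and $\sigma_2(0)\leq C$. The box with sides $\sqrt{12}\,\sigma_k(0)$ has the same covariance as $K$, up to the order of the coordinates. Its eigenvalue in degree $2$ is
\[
\frac{\pi^2}{12}\left(\sigma_1(0)^{-2}+\sigma_2(0)^{-2}\right)\geq c .
\]
Now tilt $K$ by $e^{2s/n}$. The density of $t$ becomes proportional to $(1+nt)(1-t)^{n-2}e^{2nt}$. By Laplace's method, $t$ concentrates at $1/2$, with a variance of order $1/n$. The variances of $s$ and $x$ are then of order $n^3$ and $n^2$. As $|\theta|=2/n$, Theorem \ref{T7.1} gives
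\[
\lambda_2(K)\leq\frac C{n^2}.
\]
Thus two convex bodies with the same covariance can have eigenvalues $\lambda_2$ whose ratio is at least of order $n^2$.

Finally, some dependence on $p$ is unavoidable in Theorem \ref{T7.2}. For the standard Gaussian measure, $\lambda_p=p$ and $\RR_p=1$. For a general Gaussian measure, $\lambda_p=\sum_{k\leq p}\sigma_k^{-2}$. We do not know whether $\lambda_p(\mu)$ is always comparable to
\[
\inf_{\theta\in\R^n}\Big(|\theta|^2+\sum_{k=1}^p\sigma_k(\theta)^{-2}\Big)
\]
with constants independent of both $n$ and $p$.

\end{document}
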